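\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb, mathtools, mathrsfs}
\usepackage{enumitem, fullpage, hyperref}

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\theoremstyle{plain}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\numberwithin{equation}{section}

\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\scrB}{\mathscr B}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Ad}{Ad}
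\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\id}{id}

\begin{document}
\title{The Gauss--Milgram formula for two-dimensional quantum spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kitaev predicted that a topologically ordered ground state has a real-valued chiral central charge, which obstructs gapped boundaries and is determined modulo $8$ by the anyons. We prove this for every pure state of a two-dimensional spin system whose cone algebras satisfy Haag duality, the distal split property and finiteness of the two-cone index. The central charge is defined from the modular flow of one cone algebra. It is an invariant of the phase, it vanishes in the presence of a gapped boundary, and it satisfies the Gauss--Milgram formula for arbitrary non-abelian anyons. In particular, it is rational. The same proof gives the formula for all completely rational conformal nets.
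\end{abstract}
\maketitle

\section{Introduction}

A topologically ordered spin system in two dimensions is expected to carry two invariants. One is the braided category of its anyons. The other is a real number $c$, the \emph{chiral central charge}, which counts with signs the gapless modes that every boundary must support. Kitaev \cite[Appendices D and E]{Kit} argued that $c$ is a property of the bulk ground state, and that the two invariants are related by the \emph{Gauss--Milgram formula}
\begin{equation}\label{eq:GM}
e^{2\pi i c/8}=\frac1{\cD}\sum_\rho d_\rho^2\,\theta_\rho,
\qquad \cD^2=\sum_\rho d_\rho^2 .
\end{equation}
Here $\rho$ runs over the anyon types, $d_\rho$ is the quantum dimension and $\theta_\rho$ is the twist.

Algebraic quantum field theory gives a meaning to the right-hand side. Naaijkens described the anyons of the toric code as superselection sectors localized in cones \cite{Naa11, Naa12, Naa13}, and Ogata constructed a braided category of sectors for general gapped ground states with approximate Haag duality \cite{Oga22}. Wallick \cite{Wal} extended the toric code analysis to a gapped boundary, and Ogata \cite{Oga23} then studied general boundary states. To classify the excitations in \cite{Naa13, Wal}, three properties of the cone algebras are used: Haag duality, the distal split property, and finiteness of the index of the two-cone subfactor.

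The left-hand side has been harder to define. The modular commutator of Kim, Shi, Kato and Albert \cite{KSKA} is expected to give $c$ in favorable states, but it can take spurious values \cite{GL}; see \cite{Yang} for its stability under approximate Markov conditions. For invertible states, which have no anyons, Sopenko constructed indices from permutation defects that conjecturally capture $c$ \cite{Sop24, Sop25}; see also \cite{JST}. For conformal nets, $c$ is part of the data, and Kac, Longo and Xu related it to the Gauss sum modulo $4$ \cite{KLX}. To our knowledge, no real-valued phase invariant satisfying \eqref{eq:GM} has been constructed for spin systems with anyons.

We show that the three properties above are enough. We call a pure state \emph{regular} if it has them (Definition \ref{def:regular}), and we attach to each regular state $\omega$ a real number $c(\omega)$.

\begin{thmalpha}\label{thm:A}
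Let $\omega$ be a regular state. Then $\omega$ has finitely many irreducible superselection sectors, each with a conjugate, and
\[
e^{2\pi i c(\omega)/8}=\frac1{\cD}\sum_\rho d_\rho^2\,\theta_\rho .
\]
In particular, $c(\omega)$ is rational.
\end{thmalpha}

\begin{thmalpha}\label{thm:B}
The number $c$ is additive under stacking, odd under reflection, and equal for regular states in the same phase. It vanishes if the state has a gapped boundary. For a completely rational conformal net, the same definition gives the Virasoro central charge.
\end{thmalpha}

Gapped boundaries are defined in \textsection\ref{sec:phases}, using properties proved in \cite{Wal} for the smooth boundary of the toric code. Regularity is a hypothesis throughout. We do not derive it from a spectral gap, and we do not compute a thermal conductance. Haag duality is known for a large class of models \cite{OPR}, and its approximate form implies the exact form for generic cones \cite{LvL}.

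The definition of $c$ is short. The modular flow of a suitable weight $\varphi$ on a cone algebra is a product of two commuting flows, one at each boundary ray. The flow $\alpha$ at the left ray does not preserve $\varphi$, but rescales it:
\[
\varphi\circ\alpha_t=e^{-\pi ct/12}\varphi .
\]
This is an operator algebraic version of the transport of entanglement under modular flow studied in \cite{KSKA, Fan}. To reach the anyons, we consider defects that exchange two of three copies of the system, following the use of permutation defects in \cite{KLX, Sop24}. Braiding two different defects three times gives a scalar $\nu$. A categorical computation shows that the Gauss sum is $\nu^{-6}$, and an analytic continuation of the scaling law shows that $\nu=e^{-2\pi ic/48}$. This last step was suggested by the cubic relation for multiplicative unitaries \cite{BS} and by the scaling constant of a locally compact quantum group \cite{KV}.

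We fix the setting in \textsection\ref{sec:nets}. In \textsection\ref{sec:c} we define $c$, and in \textsection\ref{sec:phases} we treat phases and boundaries. In \textsection\ref{sec:fold} we fold a cone algebra along one ray, and in \textsection\ref{sec:twist} we use the folded algebra to construct the exchange defect. We express the Gauss sum through $\nu$ in \textsection\ref{sec:gauss} and compute $\nu$ in \textsection\ref{sec:hexagon}, which proves Theorem \ref{thm:A}. Finally, in \textsection\ref{sec:cft} we treat conformal nets and complete the proof of Theorem \ref{thm:B}.

\section{Regular nets}\label{sec:nets}

Let $\fA$ be the quasi-local algebra of a spin system on $\bbZ^2$, and fix an apex that is not a site. We write $(p,q)$ for the arc of directions running counterclockwise from $p$ to $q$, and we picture it as running from left to right. Inequalities between directions refer to this cyclic order. We let $\fA(p,q)$ be the algebra of the cone over $(p,q)$. For a pure state with GNS representation $\pi_0$ on $\cH$, we set $\cR(p,q)\coloneqq\pi_0(\fA(p,q))''$.

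\begin{defn}\label{def:regular}
A \emph{regular net} consists of a dense set $\Theta\subseteq S^1$ and infinite-dimensional von Neumann algebras $\cR(p,q)$ on a separable Hilbert space $\cH$, for distinct $p,q\in\Theta$, satisfying the following.
\begin{enumerate}[label=(R\arabic*)]
\item We have $\cR(p,m)\vee\cR(m,q)=\cR(p,q)$ for $p<m<q$, and $\cR(p,q)\vee\cR(q,p)=\scrB(\cH)$. Also, $\cR(p,q)$ is generated by the algebras of arcs with closure in $(p,q)$.
\item (Haag duality) $\cR(p,q)'=\cR(q,p)$.
\item (Distal split property) If $\overline I\subseteq J$, there is a type I factor between $\cR(I)$ and $\cR(J)$.
\item (Finite index) For $x_1<x_2<x_3<x_4$, the following inclusion has finite index:
\[
\cR(x_1,x_2)\vee\cR(x_3,x_4)\subseteq\big(\cR(x_2,x_3)\vee\cR(x_4,x_1)\big)'.
\]
\end{enumerate}
A pure state is \emph{regular} if its cone algebras form a regular net for some $\Theta$.
\end{defn}

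For a pure state, (R1) is automatic if the rays in $\Theta$ contain no sites. All endpoints below lie in $\Theta$.

Each $\cR(p,q)$ is an infinite factor, separated arcs generate a spatial tensor product, and $\cR(p,q)\cap\cR(p,m)'=\cR(m,q)$. The inclusion in (R4) is irreducible, so it has a unique normal conditional expectation, always denoted $E$. If $\overline V\subseteq(p,q)$ and $X$ commutes with $M=\cR(p,q)$, then splitting off a type I factor between $\cR(V)$ and $M$ gives
\begin{equation}\label{eq:slice}
(X\vee M)\cap\cR(V)'=X\vee(M\cap\cR(V)').
\end{equation}

We will often compare two representations of a family of commuting algebras. In each case the family, together with commuting algebras for the remaining arcs, generates all bounded operators. The representations are then factorial. Hence one nonzero intertwiner makes them quasi-equivalent, and they are unitarily equivalent when both commutants are infinite.

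Weights and operator-valued weights are normal, faithful and semifinite, and a \emph{flow} is a continuous action of $\bbR$. We write $x\psi^{1/2}\in L^2(N)$ for the GNS vector of $x\in\fn_\psi$. We use the following standard facts about factors with separable predual; see \cite{Tak} for background.
\begin{enumerate}[label=(S\arabic*)]
\item Modular automorphisms are central modulo inner automorphisms. Two flows that agree at each time modulo inner automorphisms differ by a continuous cocycle, since $H^2(\bbR,\mathbb T)=0$. A cocycle perturbation of a modular flow is the modular flow of a weight.
\item Let $N$ be infinite, and let $\gamma\colon\bbR\to\Aut N$ be Borel and a homomorphism modulo inner automorphisms. Then $\Ad a_t\circ\gamma_t$ is a flow for some Borel family of unitaries $a_t\in N$. This is Sutherland's theorem \cite{Sut}, together with $H^3(\bbR,\mathbb T)=0$.
\item Let $T\colon Q\to N$ be an operator-valued weight. Then $\sigma^{\psi T}$ restricts to $\sigma^\psi$ on $N$, and to a flow independent of $\psi$ on $N'\cap Q$. Conversely, a weight on $Q$ whose modular flow restricts to $\sigma^\psi$ equals $\psi T$ for a unique $T$. The cocycle $(D\psi T:D\psi T')_t$ lies in $N'\cap Q$ and is independent of $\psi$ \cite{Haa}.
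\item For $b\in\fn_T$ there is a bounded right $N$-linear map $v_b\colon L^2(N)\to L^2(Q)$ with $v_b\psi^{1/2}=b(\psi T)^{1/2}$ for positive normal functionals $\psi$. It satisfies $v_b^*v_b=T(b^*b)$ and $v_{abx}=av_bx$ for $a\in Q$, $x\in N$ \cite[\textsection 10]{EN}. In particular, $v_b$ intertwines the left actions of those $x\in N$ that commute with $b$. Evaluating on positive vectors shows that
\begin{equation}\label{eq:vv}
J_Qb'J_Q\,v_b=b\,J_Qv_{b'}J_N,
\end{equation}
and that this operator preserves the positive cones when $b=b'$.
\item Let $N\subseteq\scrB(K)$, and let the unit vector $\chi$ define a faithful state $\psi$ on $N$. There is an operator-valued weight $\scrB(K)\to N'$ that is bounded on $|\chi\rangle\langle\chi|$ and whose flow on $N$ is $\sigma^\psi_{-t}$ \cite{Con}.
\item A finite-index irreducible endomorphism $\pi$ of $N$, with left inverse $\phi_\pi$, has a canonical isometry $S_\pi\psi^{1/2}=(\psi\phi_\pi)^{1/2}$ on $L^2(N)$. It commutes with $J_N$, preserves the positive cone, and satisfies $S_\pi x=\pi(x)S_\pi$ and $S_\pi^*xS_\pi=\phi_\pi(x)$. For a unitary $t\in N$ we have $S_{\Ad t\circ\pi}=tJ_NtJ_NS_\pi$.
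\end{enumerate}
We also use Frobenius reciprocity and traces for finite-index endomorphisms \cite{Lon}.

\begin{lem}\label{lem:cut}
Let $p<l_0<l<r<r_0<q$, and let $N$ be one of $\cR(p,l)$, $\cR(r,q)$ and $\cR(p,l)\vee\cR(r,q)$. There is an operator-valued weight $T\colon\cR(p,q)\to N$ such that $\fn_T\cap\cR(l_0,r_0)\neq0$. There is also a normal unital completely positive map $\cR(p,q)\to N$ fixing whichever of $\cR(p,l_0)$ and $\cR(r_0,q)$ lie in $N$.
\end{lem}

\begin{proof}
Choose a type I factor $F$ with $\cR(l,r)\subseteq F\subseteq\cR(l_0,r_0)$, and write $\cR(p,q)=F\otimes(F'\cap\cR(p,q))$. Apply to the first factor either the operator-valued weight from (S5) for $\cR(l,r)\subseteq F$, or a normal state. The result lies in $\cR(p,q)\cap\cR(l,r)'$, which $E$ maps onto $\cR(p,l)\otimes\cR(r,q)$. If needed, apply a faithful normal state to one of these two factors.
\end{proof}

\section{The chiral central charge}\label{sec:c}

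\begin{defn}
A \emph{modular pair} for $M=\cR(p,q)$ consists of continuous one-parameter unitary groups $u_t\in\cR(I)$ and $u_t'\in\cR(I')$ with the following properties. The arcs $I\ni p$ and $I'\ni q$ have disjoint closures, and the \emph{support} $I\cup(p,q)\cup I'$ is not dense in $S^1$. Both groups normalize $M$, and $\Ad(u_tu_t')|_M=\sigma_t^\varphi$ for some weight $\varphi$.
\end{defn}

We write $\alpha_t\coloneqq\Ad u_t|_M$ and $\beta_t\coloneqq\Ad u_t'|_M$. Since $\alpha$ commutes with $\sigma^\varphi$, there is $\kappa\in\bbR$ with
\begin{equation}\label{eq:kappa}
\varphi\circ\alpha_t=e^{\kappa t}\varphi,\qquad\varphi\circ\beta_t=e^{-\kappa t}\varphi .
\end{equation}

To construct modular pairs, choose weights $\varphi_i$ on the four arcs $(x_i,x_{i+1})$ in (R4). Let $\Delta(x_1,x_2,x_3,x_4)$ be the spatial derivative of $(\varphi_1\otimes\varphi_3)\circ E$ with respect to $\varphi_2\otimes\varphi_4$. Then $\Ad\Delta^{it}$ is the modular flow on the odd arcs and the reversed modular flow on the even arcs.

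In particular, for $p<m<q<o$, the group $\Delta(p,m,q,o)^{it}$ induces a flow $\eta_t$ on $M$. It is modular on $\cR(p,m)$ and reversed modular on $\cR(m,q)$. Modulo inner automorphisms, $\eta_t$ depends neither on the weights nor on $m$. Indeed, if we keep the weights on $(q,o)$ and $(o,p)$ fixed, the ratio of two such unitaries commutes with $\cR(q,p)$.

\begin{prop}\label{prop:pair}
Every $M=\cR(p,q)$ has a modular pair with $I$ and $I'$ as small as we like, such that $\alpha_t\beta_{-t}$ equals $\eta_t$ modulo inner automorphisms.
\end{prop}

\begin{proof}
Take $m$ and $o$ close to $p$. By Lemma \ref{lem:cut}, there are operator-valued weights $T\colon M\to\cR(m,q)$ and $T'\colon M'\to\cR(q,o)$. With $\varphi_2$ and $\varphi_3$ the weights on $(m,q)$ and $(q,o)$, set
\[
Z_t\coloneqq\big(d(\varphi_2T)/d(\varphi_3T')\big)^{it}\,\Delta(p,m,q,o)^{it}.
\]
The two factors act inversely on $\cR(m,q)$ and on $\cR(q,o)$, so $Z_t\in\cR(o,m)$. Also, $Z_t$ normalizes $M$ and acts there as $\sigma_t\eta_t$, where $\sigma$ is a modular flow.

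By (S1), $Z_sZ_tZ_{s+t}^*$ acts on $M$ as an inner automorphism. The implementing unitary commutes with $\cR(m,q)$, so it lies in $\cR(p,m)$. The same holds for $M'$ and $\cR(o,p)$. By (S2), there are Borel families of unitaries $a_t\in\cR(p,m)$ and $a_t'\in\cR(o,p)$ such that $a_ta_t'Z_t$ implements a flow on both algebras. This is a Borel projective representation of $\bbR$. After adjusting phases it is a continuous unitary group, which we call $u_{2t}$.

Now take $m$ and $o$ close to $q$. Use operator-valued weights onto $\cR(p,m)$ and $\cR(o,p)$, and replace $\Delta^{it}$ by $\Delta^{-it}$. The same argument gives $u'_{2t}\in\cR(m,o)$. Modulo inner automorphisms, we have $\alpha_{2t}=\sigma_t\eta_t$ and $\beta_{2t}=\sigma_t\eta_{-t}$. Hence $\alpha_t\beta_{-t}=\eta_t$ and $\alpha_t\beta_t=\sigma_t$ modulo inner automorphisms. By (S1), $\alpha\beta$ is a modular flow.
\end{proof}

All of our invariance results come from the following lemma.

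\begin{lem}\label{lem:compare}
Let $M_1,M_2,N_1,N_2$ be commuting factors such that $M=M_1\vee M_2$ and $N=N_1\vee N_2$ are spatial tensor products. Suppose $M\subseteq N'$ is irreducible of finite index. Let $u^{ij}$, for $i,j\in\{1,2\}$, be commuting continuous unitary groups that normalize all four factors, with $u^{ij}$ commuting with $M_{3-i}$ and $N_{3-j}$. Suppose that
\[
\Ad(u_t^{i1}u_t^{i2})|_{M_i}=\sigma_t^{\varphi_i}
\qquad\text{and}\qquad
\varphi_i\circ\Ad u_t^{i1}=e^{k_it}\varphi_i.
\]
Then $k_1+k_2=0$.
\end{lem}

\begin{proof}
Let $Z_t=\prod_{ij}u_t^{ij}$, and choose weights $\psi_j$ on $N_j$. Let $\Delta$ be the spatial derivative of $(\varphi_1\otimes\varphi_2)\circ E$ with respect to $\psi_1\otimes\psi_2$, where $E\colon N'\to M$. The cocycle $W_t=Z_t^*\Delta^{it}$ lies in $M'$ and normalizes $N_1$ and $N_2$.

Let $E'\colon M'\to N$ be the expectation. Then $W_t^*E'(W_t)\in M'\cap N'=\bbC$, and this scalar is nonzero for small $t$. Hence $W_t\in N$ for small $t$, and so for all $t$. Since $W_t$ normalizes both tensor factors, it is an elementary tensor. By (S1), $\Ad Z_t^*$ is therefore a modular flow on each $N_j$. Choose $\psi_j$ to be its weight. Then $W_t$ commutes with $M\vee N$, so $\Delta^{it}$ is a scalar multiple of $Z_t$.

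The unitary $y=u_s^{11}u_s^{21}$ thus commutes with $\Delta$. It acts as $\sigma^{\psi_1}_{-s}$ on $N_1$ and trivially on $N_2$, so it preserves $\psi_1\otimes\psi_2$. It commutes with $E$ by uniqueness of $E$. Hence $\Delta=y^*\Delta y=e^{(k_1+k_2)s}\Delta$.
\end{proof}

\begin{thm}\label{thm:welldefined}
All modular pairs of a regular net have the same constant $\kappa$.
\end{thm}

\begin{proof}
Consider pairs $(u,u')$ for $\cR(x_1,x_2)$ and $(\tilde u,\tilde u')$ for $\cR(x_3,x_4)$ with separated supports. Apply Lemma \ref{lem:compare} with $N_1=\cR(x_4,x_1)$, $N_2=\cR(x_2,x_3)$ and
\[
(u^{11},u^{12},u^{22},u^{21})=(u,u',\tilde u,\tilde u').
\]
By \eqref{eq:kappa}, the two constants agree. Any two pairs are linked by a chain of such comparisons through pairs with small supports.
\end{proof}

\begin{defn}
The \emph{chiral central charge} of a regular net is $c\coloneqq-12\kappa/\pi$.
\end{defn}

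Tensor products of modular pairs are modular pairs, so $c$ is additive under stacking of nets with a common $\Theta$. A reflection exchanges $u$ and $u'$, so it changes the sign of $c$. If one cone algebra has a trace, then $u=u'=1$ is a modular pair and $c=0$. This applies to product states.

\section{Phases and gapped boundaries}\label{sec:phases}

Let $I^\varepsilon$ be the $\varepsilon$-neighborhood of the arc $I$. We say that $\omega$ and $\omega'$ are \emph{in the same phase} if for every $\varepsilon>0$ there is an automorphism $\gamma$ of $\fA$ such that $\gamma^{\pm1}(\fA(I))\subseteq\fA(I^\varepsilon)$ for all $I$, and $\omega'$ is unitarily equivalent to $\omega\circ\gamma$. This holds for states related by a quasi-local evolution, such as the spectral flow of a gapped path; see \cite[\textsection 3]{NO} and \cite[\textsection 2]{Sop25}. By additivity, we may also allow stacking with product states.

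\begin{thm}\label{thm:phase}
Regular states in the same phase have the same chiral central charge. In particular, $c(\omega)$ does not depend on $\Theta$.
\end{thm}

\begin{proof}
We can realize the two nets $\cR$ and $\mathcal S$ on one Hilbert space, with $\cR(I)\subseteq\mathcal S(I^\varepsilon)$ and $\mathcal S(I)\subseteq\cR(I^\varepsilon)$. Choose points
\[
x_1<x_2<x_3<y_0<z<y<y'<z'<y_0'<x_4
\]
whose spacing is much larger than $\varepsilon$. We take $x_3,x_4,z,z'$ to be admissible for $\mathcal S$ and the others for $\cR$. Let $M_1=\cR(x_1,x_2)$ and $M_2=\mathcal S(x_3,x_4)$, and choose modular pairs for them with $I$ and $I'$ small. Set
\[
N_1\coloneqq\cR(y',x_1)\cap M_2',\qquad N_2\coloneqq\cR(x_2,y)\cap M_2'.
\]

The algebra $M_2$ is generated by $\cR(y,y')$ and the two algebras
\[
\mathcal S(x_3,z)\vee\cR(y_0,y)\subseteq\cR(x_2,y),\qquad
\cR(y',y_0')\vee\mathcal S(z',x_4)\subseteq\cR(y',x_1).
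\]
The expectation $E\colon(M_1\vee\cR(y,y'))'\to\cR(x_2,y)\otimes\cR(y',x_1)$ preserves commutation with these two algebras. It therefore restricts to a finite-index expectation from $(M_1\vee M_2)'$ onto $N_1\vee N_2$.

The algebra $M_1\vee M_2\vee N_1\vee N_2$ contains $\cR(x_4+2\varepsilon,x_3-2\varepsilon)$ and $\mathcal S(x_2+2\varepsilon,x_1-2\varepsilon)$, so it is $\scrB(\cH)$. Hence the $N_j$ are factors and the inclusion is irreducible. The four unitary groups satisfy the hypotheses of Lemma \ref{lem:compare}, as in the proof of Theorem \ref{thm:welldefined}, so the two constants agree.
\end{proof}

Now consider a spin system on the upper half-plane. Following \cite{Oga23}, a pure state on it is a \emph{boundary state} of $\omega$ if it is quasi-equivalent to $\omega$ on every cone whose closed arc of directions lies in $(0,\pi)$. We write $\cR_b$ for its von Neumann algebras.

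\begin{defn}
A boundary state is a \emph{gapped boundary} if there are $0<p<q<\pi$ with the following property. The algebras $N_1$ and $N_2$ of the two cones along the boundary that form the complement of the cone over $(p,q)$ generate a spatial tensor product, and $N_1\vee N_2\subseteq\cR_b(p,q)'$ has finite index.
\end{defn}

These are the two conditions established for the smooth boundary of the toric code in \cite[\textsection\textsection 11--12]{Wal}, where the index is $2$.

\begin{thm}\label{thm:boundary}
A regular state with a gapped boundary has $c=0$.
\end{thm}

\begin{proof}
Choose a modular pair $(u,u')$ for $\cR(p,q)$ whose support has closure in $(0,\pi)$. Transfer it to the boundary representation by quasi-equivalence. Apply Lemma \ref{lem:compare} with $M_1=\cR_b(p,q)$ and $M_2=\bbC$, with $(u^{11},u^{12})=(u,u')$, and with $u^{21}=u^{22}=1$. The inclusion is irreducible because the boundary state is pure.
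\end{proof}

\section{Folding a cone algebra}\label{sec:fold}

Fix $p<q<q'$, and set $M=\cR(p,q)$ and $\wt M=\cR(p,q')$. Since $\wt M$ and its commutant are infinite, we may identify $\cH$ with $L^2(\wt M)$. Write $j(x)=\overline x=JxJ$ for the modular conjugation. We define
\[
Q_l\coloneqq\cR(p,l)\vee\overline{\cR(p,l)},\qquad Q\coloneqq Q_q=M\vee\overline M .
\]
Thus $Q$ consists of two copies of $M$ joined at $p$. Similar gluings are used for conformal nets in \cite{BDH}. An element of $Q$ that commutes with $\overline M$ commutes with $J\wt MJ$ and with $\cR(q,q')$. Hence
\begin{equation}\label{eq:relcomm}
Q\cap\overline M{}'=M,\qquad Q\cap M'=\overline M .
\end{equation}

\begin{lem}\label{lem:fold}
Let $p<l<q_1<q_2$.
\begin{enumerate}[label=(\alph*)]
\item The left action of $\cR(p,l)$ and the right action of $\cR(p,q_1)$ form quasi-equivalent representations on $L^2(\cR(p,q_1))$ and on $L^2(\cR(p,q_2))$. The same holds with left and right exchanged.
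\item On $L^2(\cR(p,q_1))$, the algebra $Q_l$ is the commutant of $\cR(l,q_1)\vee\overline{\cR(l,q_1)}$.
\item For $p<m<m'<q'$, there is a type I factor between $Q_m$ and $Q_{m'}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), use a map $v_b$ for the operator-valued weight $\cR(p,q_2)\to\cR(p,q_1)$ of Lemma \ref{lem:cut}, with $b$ commuting with $\cR(p,l)$. Conjugating by $J$ gives the second statement.

For (b), let $z$ lie in the commutant, and put $X=\overline{\cR(p,l)}$. Since $z$ commutes with $\overline{\cR(l,q_1)}$, it lies in $X\vee\cR(p,q_1)$. By (a), we may represent this algebra on $L^2(\cR(p,q_2))\cong\cH$, where $X\subseteq\cR(q_2,p)$. Choose $r\in(l,q_1)$. By \eqref{eq:slice}, we have $z\in X\vee\widehat N$, where $\widehat N=\cR(p,q_1)\cap\cR(l,r)'$.

Consider $E\colon(\cR(l,r)\vee\cR(q_1,q_2))'\to\cR(q_2,l)\otimes\cR(r,q_1)$. It is $\cR(q_2,p)$-bimodular, so it maps $X\vee\widehat N$ into $Q_l\otimes\cR(r,q_1)$. But $z$ commutes with $\cR(l,q_2)$, so $z\in\cR(q_2,l)$ and $E(z)=z$. Hence $z\in Q_l$.

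For (c), apply Lemma \ref{lem:cut} to $\wt M$, with $N$ the product of two algebras and $b\in\cR(m,m')$. The map $v_b$ shows that $Q_m$ and $\cR(m',q')\vee\overline{\cR(m',q')}$ generate a spatial tensor product. Now use (b).
\end{proof}

\begin{lem}\label{lem:T0}
Let $p<m'<q$. There are operator-valued weights $T_0\colon Q\to M$ and $\wt T_0\colon Q\to\overline M$, and a minimal projection $e$ of a type I factor $F\subseteq Q_{m'}$, such that $e\in\fn_{T_0}\cap\fn_{\wt T_0}$. Modulo inner automorphisms, the flow of $\wt T_0$ on $M$ is $\eta_{-t}$.
\end{lem}

\begin{proof}
Choose $m\in(p,m')$ and $Q_m\subseteq F\subseteq Q_{m'}$. In the irreducible representation of $F$, choose a unit vector $\chi$ that is separating for $Q_m$, and let $e=|\chi\rangle\langle\chi|$. Applying (S5) to $\cR(p,m)\subseteq F$ gives an operator-valued weight $Q\to Q\cap\cR(p,m)'$ that is bounded on $e$.

The expectation $E\colon(\cR(p,m)\vee\cR(q,q'))'\to\cR(q',p)\otimes\cR(m,q)$ preserves commutation with $\overline{\cR(q,q')}$. It therefore maps $Q\cap\cR(p,m)'$ onto $\overline M\otimes\cR(m,q)$. We compose these two maps with a faithful normal state of $\cR(m,q)$ to obtain $\wt T_0$. Its flow is reversed modular on $\cR(p,m)$ and modular on $\cR(m,q)$, as claimed. The construction of $T_0$ is the mirror image, with the same $F$ and $\chi$.
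\end{proof}

\section{The exchange defect}\label{sec:twist}

Let $K=L^2(Q)$, with modular conjugation $J_K$ and positive cone $\cP$. It carries two left actions and two right actions of $M$, all commuting:
\[
L_1(x)=x,\qquad R_2(x)=\overline{x^*},\qquad R_1(x)=J_KL_1(x^*)J_K,\qquad L_2(x)=J_KR_2(x^*)J_K .
\]
Thus $Q=L_1(M)\vee R_2(M)$ and $Q'=R_1(M)\vee L_2(M)$. One can picture $K$ as a square whose four edges carry these actions.

The anti-linear involution $j$ of $Q$ has a canonical anti-unitary implementation on $K$. Let $U$ be its product with $J_K$. Then $U$ is a unitary with $U^2=1$. It commutes with $J_K$, preserves $\cP$, and exchanges $L_1$ with $L_2$ and $R_1$ with $R_2$.

Let $V=(l,r)$ have closure in $(p,q)$, and let $h\in S_n$. An endomorphism of $M^{\otimes n}$ has \emph{degree} $h$ and is \emph{localized} in $V$ if it acts as the permutation $h$ on $\cR(p,l)^{\otimes n}$ and as the identity on $\cR(r,q)^{\otimes n}$. It is \emph{transportable} if, for every such arc, it is unitarily equivalent to an endomorphism of the same degree localized there. We write $B=M\otimes M$, and $g$ for its flip.

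\begin{prop}\label{prop:s}
For every such $V$, there is an identification $K\cong L^2(M)\otimes L^2(M)$ under which $R_1,R_2$ are the usual right actions and $L_1(x)L_2(y)=s(x\otimes y)$. Here $s$ is an endomorphism of $B$ of degree $g$ localized in $V$.
\end{prop}

\begin{proof}
We first claim that the actions
\begin{equation}\label{eq:arc}
R_1(M),\qquad L_1(\cR(r,q)),\qquad L_2(\cR(p,l))
\end{equation}
are quasi-equivalent to the right action of $M$ and the left actions of $\cR(r,q)$ and $\cR(p,l)$ on $L^2(M)$.

Choose $r_0\in(l,r)$. Take $v_e$ for the operator-valued weight $T_0$ of Lemma \ref{lem:T0}, with $m'\leq r_0$. It shows that we can identify $K$ with $L^2(M)$ so that $R_1$ is the right action and $L_1(x)=x$ for $x\in\cR(r_0,q)$. Then $L_2(M)\subseteq\cR(p,r_0)$. By Lemma \ref{lem:fold}(a), conjugated by $U$, there is a unitary $y\in M$ with $L_2(x)=yxy^*$ for $x\in\cR(p,l)$.

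Let $\Xi\colon M\to\cR(p,r)$ be a map from Lemma \ref{lem:cut} that fixes $\cR(p,r_0)$, and hence is bimodular over it. For $z\in\cR(l,q)$, the operator $\Xi(yz)$ intertwines $x$ with $L_2(x)$ for $x\in\cR(p,l)$, and it commutes with the other two actions. If it vanished for all $z$, then $\Xi$ would vanish on $yM$ by (R1), which is absurd. This proves the claim.

On $L^2(M)$, the three actions generate $\cR(V)'$. By (R3), the algebra $\Gamma_V$ generated by \eqref{eq:arc} is therefore contained in a type I subfactor of $\Gamma_{V_0}$, whenever $\overline{V_0}\subseteq V$. Since $\Gamma_{V_0}$ commutes with $U\Gamma_VU$, the algebras $\Gamma_V$ and $U\Gamma_VU$ generate a spatial tensor product. Their joint commutant is infinite, so there is a unitary $K\to L^2(M)\otimes L^2(M)$ intertwining all six actions. Conjugating by $J_K$ shows that $L_1(M)$ and $L_2(M)$ also generate a spatial tensor product. Thus $s$ is a well-defined normal endomorphism of $B$, and it has the stated degree and localization.
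\end{proof}

Different choices of $V$ give equivalent endomorphisms, so $s$ is transportable. It is irreducible because $Q\vee Q'=\scrB(K)$. More generally, for endomorphisms $\rho,\rho'$ of $M$, equation \eqref{eq:relcomm} gives
\begin{equation}\label{eq:full}
\Hom\big(s\circ(\rho\otimes\id),\,s\circ(\rho'\otimes\id)\big)=s\big(\Hom(\rho,\rho')\otimes1\big).
\end{equation}
Let $\Sigma$ be the flip of $L^2(M)\otimes L^2(M)$. Then $w\coloneqq U\Sigma$ lies in $B$, intertwines $gsg$ with $s$, and satisfies $wg(w)=1$.

\begin{prop}\label{prop:Y}
The endomorphism $s$ has finite index. There is an isometry $Y\in\Hom(\id,s^2)$ such that
\[
Y^*s(Y)=d(s)^{-1}\qquad\text{and}\qquad s(w)\,w\,g(Y)=Y .
\]
\end{prop}

\begin{proof}
Let $N=\cR(p,l)\vee\cR(r,q)$ and $\widehat N=M\cap\cR(V)'$. This inclusion has finite index $\mu$. Let $m_i\in\widehat N$ be a Pimsner--Popa basis. We let these algebras act on $K$ through $L_1$, and we put $X=R_1(M)\vee R_2(M)\vee L_2(N)$. The dual expectation $y\mapsto\mu^{-1}\sum_im_iym_i^*$ from $N'$ onto $\widehat N'$ preserves $X'$. Hence $X'\cap\widehat N'\subseteq X'\cap N'$ has index at most $\mu$.

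By Proposition \ref{prop:s}, $X'\cap N'=B_V\coloneqq\cR(V)\otimes\cR(V)$. By \eqref{eq:relcomm}, we have $(X\vee L_1(M))'=L_2(\cR(V))$. Splitting off a type I factor as in \eqref{eq:slice} then gives $X'\cap\widehat N'=s(B_V)$. So $s(B_V)\subseteq B_V$ has index at most $\mu$.

This argument applies to all larger arcs $V$. Enlarging $V$ does not increase $\mu$, since $E$ restricts. A cluster point of the expectations $s(B_V)'\to B_V'$ is an expectation $s(B)'\to B'$ satisfying the Pimsner--Popa inequality. Hence $s$ has finite index.

Let $S=S_s$, and put $\Gamma=J_KJ_B$. Since $J_Ks(x)J_K=J_BxJ_B$, we have $s(x)=\Gamma x\Gamma^*$. The isometry $Y\coloneqq\Gamma S=J_KSJ_B$ commutes with $J_BBJ_B$ and satisfies $Yx=s^2(x)Y$. So $s$ is self-conjugate, and the scalar $\epsilon=Y^*s(Y)=S^*\Gamma S\Gamma^*$ has modulus $d(s)^{-1}$.

We have $S^*J_KS=\epsilon J_K$. For a unit vector $\xi$ in the positive cone of $L^2(B)$, this gives $J_BY^*S^2\xi=S^*J_KS\,S\xi=\epsilon Y\xi$. Therefore
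\[
\epsilon=\langle Y\xi,\,J_BY^*J_BS^2\xi\rangle=\langle J_BYJ_BY\xi,\,S^2\xi\rangle\geq0 .
\]

Finally, $s=\Ad w\circ gsg$, so (S6) gives $S=J_BwJ_B\,US\Sigma$. As $U$ commutes with $J_K$, we get $Y=s(w)UY\Sigma=s(w)wg(Y)$.
\end{proof}

\section{Anyons and the Gauss sum}\label{sec:gauss}

Let $\cC$ be the category of localized transportable endomorphisms of $M$.

\begin{lem}
The category $\cC$ is equivalent to the category of superselection sectors, that is, of representations equivalent to the vacuum on the complement of every cone.
\end{lem}

\begin{proof}
A sector localized in $V$ restricts to an object of $\cC$, and Haag duality identifies the intertwiners. Conversely, let $\rho\in\cC$ be localized in $V$, and extend it by the identity outside $(p,q)$. Transportability gives the superselection criterion for cones inside $(p,q)$. For the other cones, it suffices to show that $\rho$ is normal on $\cR(I)$ for each arc $I\supseteq(p,q)$.

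Write $\cR(I)=X\vee M$, where $X$ is generated by the rest of $I$. Take $\widehat N$ and $m_i$ as in the proof of Proposition \ref{prop:Y}. By \eqref{eq:slice}, we have $\cR(I)\cap\cR(V)'=X\vee\widehat N$. On this algebra, the normal map $x\mapsto\sum_i\rho(m_i)E(m_i^*x)$ sends $ny$ to $\rho(n)y$ for $n\in\widehat N$ and $y\in X$. So $\rho$ is normal there. It is also normal on a type I factor $F$ between $\cR(V)$ and $M$. Hence it is normal on $\cR(I)=F\otimes(F'\cap\cR(I))$.
\end{proof}

Let $\pi$ and $\pi'$ be localized transportable endomorphisms of $M^{\otimes n}$, with $\pi$ of degree $h$. Let $t$ be a unitary transporting $\pi'$ to the left of $\pi$. The \emph{crossed braiding} is
\[
\varepsilon(\pi,\pi')\coloneqq h(t)^*\pi(t)\in\Hom(\pi\pi',\,h\pi'h^{-1}\pi).
\]
It is independent of $t$, natural, and multiplicative in both arguments. The proof in \cite[\textsection 2]{Mug} uses only Haag duality and transportability, and it applies here. For $n=1$ this is the braiding of $\cC$. For irreducible $\rho$ of finite index, the twist is defined by $\phi_\rho(\varepsilon(\rho,\rho))=\theta_\rho/d_\rho$.

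Fix $s$ localized in $V=(l,r)$, and let $\rho\in\cC$ be localized to the right of $\overline V$. Write $\rho_1=\rho\otimes\id$ and $\rho_2=\id\otimes\rho$. These commute with $s$, and we have unitaries
\[
\tau\coloneqq\varepsilon(s,\rho_1)\colon s\rho_1\to s\rho_2,\qquad
\tau'\coloneqq\varepsilon(s,\rho_2)\colon s\rho_2\to s\rho_1 .
\]

\begin{prop}\label{prop:anyons}
The category $\cC$ has finitely many irreducible objects up to equivalence. Each has a conjugate, and every object is a direct sum of them. Moreover,
\[
s^2\cong\bigoplus_\rho\rho\otimes\overline\rho .
\]
In particular, $d(s)=\cD$.
\end{prop}

\begin{proof}
We regard objects of $\cC$ as representations of the algebra generated by $M$ and $M'$. For any $\rho$ as above, $v=s(\tau)Y$ is an isometry in $\Hom(\rho_1,s^2\rho_2)$. By naturality, $v(z\otimes1)=(1\otimes z)v$ for $z\in\End(\rho)$. Hence
\begin{equation}\label{eq:embed}
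v\,(\rho(x)z\otimes1)=s^2(x\otimes1)(1\otimes z)\,v .
\end{equation}
The operators $s^2(x\otimes1)$ lie in $\scrB(\cH)\otimes\cR(V)$, while $z$ is localized away from $\overline V$. So if $\rho$ is factorial, \eqref{eq:embed} shows that its image and its commutant generate a spatial tensor product. Thus every factorial $\rho$ is of type I.

Now $s^2$ has trivial degree and finite index, so it is a finite sum of irreducibles. The restriction of one of them to the first layer is factorial and equivalent to an object of $\cC$, so it is of type I. Hence each summand has the form $\rho\otimes\rho'$, with $\rho,\rho'\in\cC$ irreducible of finite index. By \eqref{eq:embed} with $z=1$, every object of $\cC$ is a direct sum of first factors of these summands. Frobenius reciprocity, the unitary $\tau'$ and \eqref{eq:full} give
\[
\Hom(\rho\otimes\rho',s^2)\cong\Hom\big(s\circ(\rho\otimes\rho'),s\big)\cong\Hom(\rho\rho',\id).
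\]
So $\rho'\cong\overline\rho$, and each $\rho\otimes\overline\rho$ occurs once.
\end{proof}

\begin{lem}\label{lem:tau}
If $\rho$ is irreducible, then $\tau'\tau=\overline{\theta_\rho}$.
\end{lem}

\begin{proof}
By \eqref{eq:full}, $\tau'\tau$ is a scalar $\zeta$. Naturality of $\varepsilon(\rho_2,\cdot)$ gives $\rho_2(\tau')=\tau's(\varepsilon(\rho_2,\rho_2))$, so
\[
\varepsilon(s,\rho\otimes\rho)=\rho_2(\tau')\tau=\tau'\,s(\varepsilon(\rho_2,\rho_2))\,\tau .
\]
The normalized trace of this operator is $\zeta\theta_\rho/d_\rho$. It suffices to show that this number is positive.

Let $S=S_\rho$, acting on $L^2(M)$. We claim that $S\otimes1$ preserves $\cP$. Take $e$ and $T_0$ from Lemma \ref{lem:T0}, with $m'<l$. Since $S$ commutes with the left action of $\cR(p,r)$, it lies in the algebra generated by the left action of $\cR(r,q)$ and the right action of $M$. Hence $(S\otimes1)v_e=v_eS$. Also, $S\otimes1$ commutes with $J_KeJ_K$. Let $\psi$ be a faithful normal state of $M$, and let $\xi=J_KeJ_Kv_e\psi^{1/2}$. By (S4), both $\xi$ and $(S\otimes1)\xi$ lie in $\cP$.

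For $a$ in the algebraic tensor product $M\odot\overline M$, with $a'=(\rho\odot\id)(a)$, we have
\[
(S\otimes1)\,aJ_KaJ_K=a'J_Ka'J_K\,(S\otimes1).
\]
By Kaplansky density, $S\otimes1$ maps $aJ_KaJ_K\xi$ into $\cP$ for all $a\in Q$. The vector $\xi$ has support $e$, so a convex combination of such vectors, formed with the matrix units of $F$, is cyclic and separating. These vectors therefore generate $\cP$ as a closed convex cone, which proves the claim. Conjugating by $U$ shows that $1\otimes S$ also preserves $\cP$.

Let $t$ transport $\rho$ into $(p,l)$, and let $\wt S=tJ_MtJ_MS$ be the canonical isometry of $\Ad t\circ\rho$. By Lemma \ref{lem:fold}(b), $\wt S\in Q_l$. Hence $b=1\otimes\wt S$ lies in $Q$, and $J_KbJ_K=\wt S\otimes1$. With $a=L_1(t)R_2(t^*)\in Q$, we get
\[
\big(aJ_KaJ_K(S\otimes S)\big)^*\,bJ_KbJ_K=(S\otimes S)^*s(t\otimes t)^*(t\otimes t)(S\otimes S)=\phi_{\rho\otimes\rho}\big(\varepsilon(s,\rho\otimes\rho)^*\big).
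\]
The right-hand side is the complex conjugate of the normalized trace. Both $aJ_KaJ_K(S\otimes S)$ and $bJ_KbJ_K$ preserve the self-dual cone $\cP$, so this scalar is nonnegative. It is nonzero, which completes the proof.
\end{proof}

We now pass to three layers. For $i\neq j$, let $s_{ij}$ be $s$ acting on the layers $i$ and $j$, in this order. We identify $s_{ji}$ with $s_{ij}$ by means of $w$. Since $wg(w)=1$, the formal sum of these endomorphisms over the three transpositions is an $S_3$-equivariant object. The crossed braiding therefore gives unitaries
\[
\sigma\colon s_as_b\to s_{aba}s_a
\]
for transpositions $a,b$, and these satisfy the braid relations. By Proposition \ref{prop:Y}, the three copies of $Y$ form an equivariant morphism. Naturality then gives
\begin{equation}\label{eq:cups}
\sigma_2\sigma_1(1\otimes Y)=Y\otimes1,\qquad\sigma_1\sigma_2(Y\otimes1)=1\otimes Y,
\end{equation}
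where $\otimes$ now denotes the categorical product and we sum over colors.

Since $\Hom(\id,s^2)$ is one-dimensional, $\sigma Y=\lambda Y$ for a phase $\lambda$. For $a\neq b$, Proposition \ref{prop:anyons} gives $\End(s_as_b)\cong\Hom(s_a^2,s_b^2)=\bbC$. So $\sigma^3$ acts on $s_as_b$ as a scalar $\nu$. By symmetry, $\lambda$ and $\nu$ do not depend on the colors.

\begin{prop}\label{prop:gauss}
We have $\cD^{-1}\sum_\rho d_\rho^2\theta_\rho=\lambda^{-2}=\nu^{-6}$.
\end{prop}

\begin{proof}
First consider a single color, so that $\sigma=w\,\varepsilon(s,s)$. Naturality gives $\sigma\tau=s(\tau)\sigma$ and $\tau's(\tau)Y=Y$. The element $v=s(\tau)Y$ spans $\Hom(\rho_1,s^2\rho_2)$, and by Lemma \ref{lem:tau} it equals $\tau'^*Y=\theta_\rho\tau Y$. Hence
\[
\sigma v=\theta_\rho\,s(\tau)\sigma Y=\lambda\theta_\rho v .
\]
By Frobenius reciprocity, $\sigma$ acts as $\lambda\theta_\rho$ on the summand $\rho\otimes\overline\rho$ of $s^2$. Its normalized trace is thus $\lambda\cD^{-2}\sum_\rho d_\rho^2\theta_\rho$. On the other hand, by \eqref{eq:cups} and Proposition \ref{prop:Y}, this trace is
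\[
Y^*s(\sigma)Y=(\sigma Y)^*s(Y)=\overline\lambda\,\cD^{-1}.
\]
This proves the first equality.

Now let $y$ and $y'$ be the parts of $1\otimes Y$ and $Y\otimes1$ in which the three colors are not all equal. They also satisfy \eqref{eq:cups}. In addition, $\sigma_2y=\lambda y$, $\sigma_1^3y=\nu y$ and $\sigma_2^3y'=\nu y'$. Therefore
\[
\sigma_2\sigma_1(\sigma_1y)=\nu\,\sigma_2\sigma_1^{-1}y=\nu\,\sigma_2^2y'=\nu^2\sigma_2^{-1}y'=\nu^2\,\sigma_1y .
\]
The full twist $(\sigma_2\sigma_1)^3$ is central, so it acts on $y$ as $\nu^6$. It also equals $\sigma_2^2\cdot\sigma_1\sigma_2^2\sigma_1$, which acts on $y$ as $\lambda^2$.
\end{proof}

\section{The hexagon}\label{sec:hexagon}

In this section we show that $\nu=e^{i\kappa/2}$. Fix a modular pair for $M$ as in Proposition \ref{prop:pair}. Choose $m'\in(p,q)$ such that $\alpha$ is trivial on $\cR(m',q)$ and $\beta$ is trivial on $\cR(p,m')$. Extend $\alpha$ to $\wt M$, and let $D^{it}$ be its canonical implementation on $L^2(\wt M)$. By Lemma \ref{lem:fold}(b), we have $D^{it}\in Q_{m'}$. Also, $j(D^{it})=D^{it}$, so $j(D)=D^{-1}$. Let $\overline\varphi$ be the weight on $\overline M$ corresponding to $\varphi$.

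\begin{lem}\label{lem:T}
There are operator-valued weights $T\colon Q\to M$ and $\wt T=jTj\colon Q\to\overline M$, and a weight $\Phi$ on $Q$ whose modular flow fixes $D$, such that $\varphi T=\Phi_D$ and $\overline\varphi\wt T=\Phi_{D^{-1}}$. The flow of $\wt T$ on $M$ is $\alpha_{-t}\beta_t$, and
\begin{equation}\label{eq:Tscale}
T\circ\Ad D^{it}=e^{-\kappa t}\,\alpha_t\circ T .
\end{equation}
\end{lem}

\begin{proof}
By Proposition \ref{prop:pair} and Lemma \ref{lem:T0}, $\alpha_{-t}\beta_t$ is a cocycle perturbation of the flow of $\wt T_0$ on $M$. Perturb $\overline\varphi\wt T_0$ by this cocycle. By (S3), the result has the form $\overline\varphi\wt T$. Its modular flow acts as $\alpha_{-t}\beta_t$ on $M$ and as $j\alpha_{-t}\beta_{-t}j$ on $\overline M$. It thus agrees with $\Ad D^{-it}$ on $Q_{m'}$, and in particular fixes $D$.

Set $\Phi=(\overline\varphi\wt T)_D$. Its modular flow is $\beta_t$ on $M$ and $j\beta_{-t}j$ on $\overline M$. Hence $\Phi\circ j$ is proportional to $\Phi$, and they are equal since $j^2=\id$. With $T=j\wt Tj$, we get $\varphi T=\Phi_{D^{-1}}\circ j=\Phi_D$. This weight is invariant under $\Ad D^{it}$. Equation \eqref{eq:Tscale} then follows from \eqref{eq:kappa} and the uniqueness in (S3).
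\end{proof}

We write $\Lambda(b)=b(\varphi T)^{1/2}$ and $\wt\Lambda(b)=b(\overline\varphi\wt T)^{1/2}$. We need elements $b$ on which $T$, $\wt T$, $\Lambda$ and $\wt\Lambda$ are all finite.

Take $e$, $T_0$ and $\wt T_0$ from Lemma \ref{lem:T0}. For a faithful normal state $\psi$ on $\overline M$, put $\Psi=\psi\wt T$ and $\Psi_0=\psi\wt T_0$, and let $z_t=(D\Psi:D\Psi_0)_t$. By (S3) and \eqref{eq:relcomm}, $z_t$ lies in $M$ and is independent of $\psi$. For $x\in\fn_\varphi$ and a Gaussian $G$, set
\[
y=\int G(t)\,\Psi_0^{it}x\Psi^{-it}\,dt=\int G(t)\,z_t^*\,\alpha_{-t}\beta_t(x)\,dt\in\fn_\varphi .
\]
Shifting the contour gives $y\Psi^{1/2}=\Psi_0^{1/2}y^\sharp$, with $y^\sharp\in M$ independent of $\psi$. So $\|ey\Psi^{1/2}\|\leq\|y^\sharp\|\,\|e\Psi_0^{1/2}\|$ for all $\psi$, and hence $ey\in\fn_{\wt T}$. Such $y$ are strongly dense in $M$. In the same way, we get a strongly dense set of $y'\in\fn_{\overline\varphi}$ with $ey'\in\fn_T$. Since $y$ and $y'$ commute,
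\[
eyy'\in\fn_T\cap\fn_{\wt T}\cap\fn_{\varphi T}\cap\fn_{\overline\varphi\wt T}.
\]

A \emph{test element} is an element $b=eyy'f(\log D)D^{z_0}$, with $f$ a Gaussian and $z_0\in\bbC$. It is an integral of the elements $eyy'D^{it}$ against a function of Gaussian decay. By \eqref{eq:Tscale}, it lies in the same four ideals. If $b$ is a test element, then so is $bD^z$. The operators $bD^z$ and $v_{bD^z}$ and the vectors $\Lambda(bD^z)$ and $\wt\Lambda(bD^z)$ are entire in $z$. Lemma \ref{lem:T} gives
\begin{equation}\label{eq:shift}
\wt\Lambda(b)=\Lambda(bD^{-1}).
\end{equation}

Let $K_{ij}$ be a copy of $K$ whose actions $L_1,R_1$ are assigned to layer $i$ and whose actions $L_2,R_2$ are assigned to layer $j$. We identify $K_{ij}$ with $K_{ji}$ by $U$. The $M^{\otimes3}$-bimodule of the endomorphism $s_{32}s_{21}$ is the Connes fusion
\[
\mathbf K=K_{21}\boxtimes K_{32},
\]
taken over layer $2$ with respect to $\varphi$. This is a hexagon, with edges $L_i$ and $R_i$ for $i=1,2,3$, and it is irreducible. The braiding is a bimodule unitary $\sigma\colon K_{21}\boxtimes K_{32}\to K_{32}\boxtimes K_{13}$.

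Let $\pi_{ij}$ be the action of $Q$ in which $M$ acts by $L_i$ and $\overline M$ acts by $R_j$. The actions $\pi_{21}$ and $\pi_{32}$ are normal on the source of $\sigma$, and $\pi_{32}$ and $\pi_{13}$ are normal on its target. So all three are normal on both.

For a test element $b$, the vector $\Lambda(b)\in K_{ij}$ is bounded for the right action of layer $i$, with associated operator $v_b$. Similarly, $\wt\Lambda(b)\in K_{ij}$ is bounded for the left action of layer $j$.

\begin{lem}\label{lem:natural}
For test elements $b,b'$ and any $\xi\in K_{32}$,
\[
\pi_{13}(b')\,\sigma\big(\Lambda(b)\boxtimes\xi\big)=\pi_{21}(b)\big(\xi\boxtimes\wt\Lambda(b')\big).
\]
\end{lem}

\begin{proof}
We have $\Lambda(b)\boxtimes\xi=(v_b\boxtimes1)\xi$, which makes sense for all $b\in\fn_T$. Replacing $b$ by $bx$, with $x\in M$, changes both sides by replacing $\xi$ with $L_2(x)\xi$. A test element is an integral of elements $(ey'D^{it})\,\alpha_{-t}(y)$. So we may assume that $b\in\fn_T$ lies in $\cR(p,m')\vee\overline M$.

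Realize $K_{21}$ by an endomorphism $s_{21}$ localized in $(l,r)$, with $m'<l$. Realize $K_{32}$ by an endomorphism $s_{32}'$ localized further to the right. Then $s_{32}'s_{21}=s_{31}s_{32}'$. The bimodules $K_{21}\boxtimes K_{32}$ and $K_{32}\boxtimes K_{31}$ are both realized on $L^2(M)^{\otimes3}$ by this endomorphism, and the braiding is the identity.

The map $v_b\colon L^2(M)\to L^2(M)\otimes L^2(M)$ is right $M$-linear and intertwines the left action of $\cR(r,q)$. It is therefore a column of elements of $\cR(p,r)$. The operator $v_b\boxtimes1$ is obtained by applying $s_{32}'$ to these entries, which moves them from layer $2$ to layer $3$. Thus $v_b\boxtimes1$ is the map $v_b$ of $K_{31}$, acting on layer $3$. For the same reason, $\pi_{21}(b)$ is the left action of $b$ on $K_{31}$.

In $K_{31}$, the action $\pi_{13}(b')$ is $Ub'U=J_Kj(b')J_K$. The vector $\wt\Lambda(b')\in K_{13}$ becomes $U\wt\Lambda(b')=J_K\Lambda(j(b'))$, and fusing with it is the map $J_Kv_{j(b')}J_M$ on layer $3$. The desired identity now reads
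\[
J_Kj(b')J_K\,v_b=b\,J_Kv_{j(b')}J_M,
\]
which is \eqref{eq:vv}.
\end{proof}

\begin{prop}\label{prop:nu}
We have $\nu=e^{i\kappa/2}$.
\end{prop}

\begin{proof}
For test elements $b_1,b_2,b_3$, define
\[
\Omega(b_1,b_2,b_3)\coloneqq\pi_{13}(b_3)\big(\Lambda(b_1)\boxtimes\wt\Lambda(b_2)\big)\in\mathbf K .
\]
This is nonzero for some choice. Indeed, first take unsmoothed elements $eyy'$. Choose $b_2\neq0$, and then choose $b_1$ and $b_3$ in turn, using the density of the $y$ and $y'$ and the fact that $M$ and $Q$ are factors. Then take the Gaussians $f$ close to $1$.

Let $\varrho$ be the unitary on $\mathbf K$ given by $\sigma$ followed by the relabeling $i\mapsto i-1$ of the layers. The braiding commutes with relabelings, so $\varrho^3=\nu$. By \eqref{eq:shift} and Lemma \ref{lem:natural},
\[
\varrho\,\Omega(b_1,b_2,b_3)=\Omega(b_2D^{-1},b_3,b_1).
\]
Consider the entire function $\mathcal F(z)=\Omega(b_1D^z,b_2D^z,b_3D^z)$. Applying $\varrho$ three times gives
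\begin{equation}\label{eq:cube}
\nu\,\mathcal F(0)=\mathcal F(-1).
\end{equation}

We now compute $\mathcal F$ on the imaginary axis. The unitary $A_t=D^{it}J_KD^{it}J_K$ on $K$ implements $\alpha_t$ on all four edges. It satisfies $A_t\Lambda(b)=\Lambda(D^{it}bD^{-it})$, and likewise for $\wt\Lambda$. We have $\|\Lambda(b)\boxtimes\xi\|^2=\langle\xi,L_2(T(b^*b))\xi\rangle$. By \eqref{eq:Tscale}, the formula
\[
W_t\big(\Lambda(b)\boxtimes\xi\big)\coloneqq e^{\kappa t/2}\,A_t\Lambda(b)\boxtimes A_t\xi
\]
therefore defines a continuous unitary group on $\mathbf K$. It implements $\alpha_t$ on all six edges, and so does $\pi_{21}(D^{it})\pi_{32}(D^{it})\pi_{13}(D^{it})$. By irreducibility, the latter equals $e^{i\delta t}W_t$ for some $\delta\in\bbR$.

Since $\Lambda(bD^{it})=D^{it}A_{-t}\Lambda(b)$, and likewise for $\wt\Lambda$, we obtain
\[
\mathcal F(it)=e^{\kappa t/2}\,\pi_{13}(b_3)\,\pi_{13}(D^{it})\pi_{21}(D^{it})\pi_{32}(D^{it})\,W_{-t}\big(\Lambda(b_1)\boxtimes\wt\Lambda(b_2)\big)=e^{\kappa t/2+i\delta t}\mathcal F(0).
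\]
Analytic continuation to $t=i$ gives $\mathcal F(-1)=e^{i\kappa/2-\delta}\mathcal F(0)$. Since $|\nu|=1$, equation \eqref{eq:cube} forces $\delta=0$ and $\nu=e^{i\kappa/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The statements about sectors are Proposition \ref{prop:anyons}. By Propositions \ref{prop:gauss} and \ref{prop:nu},
\[
\frac1\cD\sum_\rho d_\rho^2\theta_\rho=\nu^{-6}=e^{-3i\kappa}=e^{2\pi ic/8}.
\]
In a unitary braided fusion category, the squared modulus of the left-hand side is the sum of $d_\rho^2\theta_\rho$ over the transparent simple objects. On these objects $\theta$ is a $\pm1$-valued grading, so this sum is either zero or their total dimension $\sum d_\rho^2$. Here it equals $1$, so the category is modular. Its normalized Gauss sum is then a root of unity by Vafa's theorem \cite[\textsection 8.18]{EGNO}. Hence $c$ is rational.
\end{proof}

\begin{cor}
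If the normalized Gauss sum of a regular state is not $1$, then all of its cone algebras are of type $\mathrm{III}$, and no regular state in its phase has a gapped boundary. Regular states with braided equivalent anyon theories have chiral central charges that agree modulo $8$.
\end{cor}

\begin{proof}
Combine Theorem \ref{thm:A} with Theorems \ref{thm:phase} and \ref{thm:boundary}, and recall that $c=0$ if some cone algebra has a trace.
\end{proof}

\section{Conformal nets}\label{sec:cft}

A completely rational diffeomorphism covariant conformal net \cite{KLM} is a regular net with $\Theta=S^1$. We orient the circle so that translations with positive generator move to the right.

\begin{prop}\label{prop:cft}
The chiral central charge of such a net is its Virasoro central charge $c_{\mathrm{Vir}}$.
\end{prop}

\begin{proof}
We use the coordinate $x$ on the line and take $M=\cR(0,\infty)$. The smeared stress tensor $\mathsf T$ has vanishing vacuum expectation and satisfies
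\[
i[\mathsf T(f),\mathsf T(h)]=\mathsf T(f'h-fh')-\frac{c_{\mathrm{Vir}}}{24\pi}\int f'''h\,dx
\]
(see \cite{FH}). The modular operator of the vacuum is $e^{-\mathsf T(y_0)}$, where $y_0=2\pi x$ \cite{BGL}.

For a smooth vector field $h$ compactly supported in $(0,\infty)$, the cocycle $e^{-it\mathsf T(y_0+h)}e^{it\mathsf T(y_0)}$ lies in $M$. It defines a weight $\psi_h$ whose spatial derivative with respect to the vacuum state of $M'$ is $e^{-\mathsf T(y_0+h)}$. By Jensen's inequality, $\psi_h(1)\geq1$.

Choose smooth vector fields $f$ and $f_\infty$ with small disjoint supports that equal $y_0$ near $0$ and near $\infty$, respectively. Then $u_t=e^{-it\mathsf T(f)}$ and $u_t'=e^{-it\mathsf T(f_\infty)}$ form a modular pair. Its weight is $\varphi=\psi_k$, where $k=f+f_\infty-y_0$ on $(0,\infty)$.

Let $y_0+h^t$ be the restriction to $(0,\infty)$ of the image of $y_0+h$ under the flow of $f$. Let $a_t(h)$ be the scalar term in $u_t^*\mathsf T(h)u_t$. The weights $\psi_h\circ\alpha_t$ and $\psi_{h^t}$ have the same modular flow. By the Trotter formula, a cocycle $e^{-is\mathsf T(y+h)}e^{is\mathsf T(y)}$, with $y$ vanishing at $0$ and $\infty$, depends on $y$ only through its restriction to $(0,\infty)$. Conjugating the cocycle of $\psi_h$ by $u_t^*$ therefore gives
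\[
\psi_h\circ\alpha_t=e^{n(t)-a_t(h)}\,\psi_{h^t},
\]
with $n(t)$ independent of $h$.

Taking $h=0$ and evaluating at $1$ shows that $n(t)\leq0=n(0)$. Taking $h=k$, for which $k^t=k$, shows that $n(t)=\kappa t+a_t(k)$. So $n$ is smooth and $n'(0)=0$. Hence
\[
\kappa=\frac{c_{\mathrm{Vir}}}{24\pi}\int_0^\infty f'''\,(f-2\pi x)\,dx=\frac{c_{\mathrm{Vir}}}{24\pi}\cdot(-2\pi^2)=-\frac{\pi c_{\mathrm{Vir}}}{12}.
\qedhere
\]
\end{proof}

Together with \textsection\ref{sec:c} and Theorems \ref{thm:phase} and \ref{thm:boundary}, this completes the proof of Theorem \ref{thm:B}. The proof of Theorem \ref{thm:A} used only the axioms of a regular net, so we also obtain the following.

\begin{cor}
Every completely rational diffeomorphism covariant conformal net satisfies \eqref{eq:GM}, with $c$ its Virasoro central charge and $\theta_\rho$ the statistics phases of its sectors.
\end{cor}

Finally, we show that the chiral values do occur for spin systems.

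\begin{prop}
For every such conformal net $\mathcal A$, there is a regular pure state of qubits on $\bbZ^2$ with $c=c_{\mathrm{Vir}}$.
\end{prop}

\begin{proof}
Let $\Theta$ be a countable dense set of rays containing no sites, exhausted by finite sets $\Theta_n$. We construct unitary conjugates $\mathcal A_n$ of $\mathcal A$, finite sets of sites exhausting $\bbZ^2$, and commuting copies of $M_2(\bbC)$ indexed by these sites. We require that $\mathcal A_n(I)=\mathcal A_{n-1}(I)$ when $I$ has endpoints in $\Theta_{n-1}$. We also require that the copy of a site lie in $\mathcal A_n(I)$ when $I$ has endpoints in $\Theta_n$ and contains its direction.

Both conditions can be kept when we add endpoints, since any two unital embeddings of a matrix algebra in $\mathcal A_{n-1}(I)$ are conjugate by a unitary of that factor. The factors are hyperfinite of type $\mathrm{III}$, and the net is strongly additive. So at each stage we can add sites in each minimal arc until their algebras approximate any given finite subset of the algebras already fixed.

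A diagonal argument gives an irreducible representation of $\fA$ whose cone algebras, for any finite set of endpoints, are simultaneously conjugate to those of $\mathcal A$. Condition (R1) is automatic. The other axioms and the definition of $c$ involve only finitely many endpoints at a time, so every vector state has the required properties.
\end{proof}

We do not claim that these last states are gapped ground states.

\end{document}
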